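\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
\textbf{\large DESTRUCTION OF LAGRANGIAN TORI\\ FAR FROM INTEGRABILITY}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\small {\sc Abstract.} For an arbitrary positive definite Hamiltonian system with $d$ degrees of freedom, we show that a $C^r$-small potential reduces the Mather set of any given rotation vector to dimension at most $r+1$. Hence, if $r<d-1$, it destroys the Lagrangian tori with that rotation vector which carry an invariant measure of full support. For a given cohomology class, the Ma\~n\'e set of a $C^r$-generic potential has dimension at most $r-1$, so the class contains no Lagrangian torus if $r<d+1$.
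\end{quote}

\section{\sc Introduction and main results}

How smooth can a small perturbation be and still break an invariant torus? For an integrable twist map, Herman \cite{H1} broke the circle of any given rotation number by perturbations small in $C^r$, $r<3$. For $H_0=\frac12|y|^2$ with $d$ degrees of freedom, he broke all Lagrangian tori when $r<d+1$ \cite{H2}, and Cheng and Wang \cite{CW} broke the torus of any given rotation vector when $r<2d$. Analytic examples for very well approximable frequencies are due to Forni \cite{Fo} and Bessi \cite{B}. In the other direction, KAM theory shows that tori with frequencies of constant type survive when $r>2d$ \cite{P,S}.

These constructions start from an integrable system, whose resonances are explicit. Mather \cite{M1} did without this assumption: he destroyed the Liouville circles of an arbitrary twist map. His proof uses the order of the real line. In higher dimension a Lagrangian torus can carry any smooth flow, and we know of no counterpart of his theorem. So one may ask whether some non-integrable system has a torus much more robust than the KAM tori, for instance one that survives all $C^3$-small potentials although $d$ is large.

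A related conjecture of Ma\~n\'e \cite{Ma} says that, in a fixed cohomology class, a generic potential reduces the minimizing set to a periodic orbit or an equilibrium. Figalli and Rifford \cite{FR} proved density of such potentials in the $C^1$ topology. Contreras \cite{Co}, using \cite{CFR}, proved the conjecture on surfaces in the $C^2$ topology. These results do not go beyond $C^2$, and they do not preserve the rotation vector.

We treat all systems, all dimensions and all finite regularities. Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. Let $H$ be any $C^2$ Tonelli Hamiltonian on $T^*M$, that is, superlinear and with positive definite Hessian in the fibres. For real $r\ge2$, let $\cC^r$ be the closure of $C^\infty(M)$ in the $C^r$ norm. By dimension we mean lower box dimension, which bounds Hausdorff dimension from above. The other terms are defined below.

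\begin{Theorem}\label{main}
Let $\omega\in H_1(M,\R)$ and $r\ge2$.
\begin{itemize}
\item[(i)] For a dense set of $V\in\cC^r$, the Mather set of $H-V$ with rotation vector $\omega$ has dimension at most $r+1$.
\item[(ii)] If $r<d-1$, there are $V_n\in C^\infty(M)$ tending to $0$ in $C^r$ such that no Lagrangian graph of $H-V_n$ carries an invariant probability measure of full support with rotation vector $\omega$.
\item[(iii)] If $r<d-1$, no Lagrangian graph of $H$ persists continuously, whatever its dynamics. That is, there is no $C^r$-continuous map $V\mapsto c(V)\in H^1(M,\R)$, defined on a $C^r$-neighbourhood of $0$ in $C^\infty(M)$, such that each $H-V$ has a Lagrangian graph of class $c(V)$.
\end{itemize}
\end{Theorem}

Part (ii) applies to every torus whose flow is minimal, or preserves a volume, or is topologically conjugate to a linear flow. Theorem \ref{main} follows from the next result, which says that large minimizing sets have infinite codimension.

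\begin{Theorem}\label{family}
Let $P$ be a compact cube of any finite dimension, and let $p\mapsto c_p\in H^1(M,\R)$ be continuous. For a residual set of families $(V_p)\in C^0(P,\cC^r)$, the Ma\~n\'e set of $H-V_p$ in the class $c_p$ has dimension at most $r+1$ for every $p\in P$.
\end{Theorem}

Without parameters the bound is better.

\begin{Theorem}\label{single}
Let $c\in H^1(M,\R)$. For a residual set of $V\in\cC^r$, the Ma\~n\'e set of $H-V$ in the class $c$ has dimension at most $r-1$. If $r<d+1$, then for an open and dense set of $V\in\cC^r$ this set is not all of $M$, and $H-V$ has no Lagrangian graph of class $c$.
\end{Theorem}

The dimension bounds depend on neither $H$ nor $M$. Linear growth in $r$ is necessary in Theorem \ref{main}(i): for $r>4$, KAM theory on $\T^d$, with $d$ the largest integer below $r/2$, rules out any bound less than $r/2-1$. Thus the regularity needed for the continuous persistence of a torus is, in every positive definite system, at least about half of the KAM threshold.

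In two respects we obtain less for a general $H$ than \cite{CW} obtains for $H_0$. We do not reach the exponent $2d$. Also, Theorem \ref{main}(ii) leaves open the possibility of a torus all of whose invariant measures have proper support, although (iii) and Theorem \ref{single} do cover such tori.

We now fix the definitions. Identify $H^1(M,\R)$ with a linear space of smooth closed $1$-forms.

\begin{Definition}
A Lagrangian graph of class $c$ is the graph of $c+du$, $u\in C^{1,1}(M)$, provided it is invariant under the Hamiltonian flow. When $M=\T^d$ it is called a Lagrangian torus.
\end{Definition}

Let $L$ be the Lagrangian of $H$. We call $K=L-c+V$, with $V\in C^2(M)$, a \emph{system}; it describes $H-V$ in the class $c$. Curves are piecewise $C^1$, $|\gamma|$ is the duration of $\gamma$, and integrals along curves are taken in time. A \emph{loop} is a closed curve of positive duration. Set
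\[
m(K)=\inf_{\gamma\ \mathrm{loop}}\frac1{|\gamma|}\int_\gamma K,\qquad
A_K(\gamma)=\int_\gamma\big(K-m(K)\big),
\]
and let $\Phi_K(y,y')$ be the infimum of $A_K$ over curves of any duration from $y$ to $y'$.

\begin{Definition}
A curve $x:\R\to M$ is semi-static if $A_K(x|_{[s,t]})=\Phi_K(x(s),x(t))$ for all $s<t$. The Ma\~n\'e set $\cN(K)\subset M$ is the union of the semi-static curves.
\end{Definition}

An invariant probability measure $\mu$ on $TM$ has \emph{rotation vector} $\omega$ if $\int c\,d\mu=\langle c,\omega\rangle$ for all $c$. Let $\beta_V(\omega)$ be the least value of $\int(L+V)\,d\mu$ among such measures. The \emph{Mather set} $\cM^\omega(V)\subset M$ is the closure of the union of the projected supports of the measures attaining it. We use the following standard facts \cite{M2,CI,CP,FGS}.

\begin{itemize}
\item[(F1)] $m(K)$ is the minimum of $\int K\,d\mu$ over invariant probability measures; the measures attaining it are called minimizing. The function $\alpha_V(c)=-m(L-c+V)$ is convex and superlinear, with convex conjugate $\beta_V$, and $|\alpha_V-\alpha_{V'}|\le\|V-V'\|_{C^0}$.
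\item[(F2)] Semi-static curves are orbits of energy $\partial_vK\cdot v-K=-m(K)$. They fill a non-empty compact invariant subset of $TM$, which contains the support of every minimizing measure and is upper semicontinuous in $(c,V)\in H^1\times C^2$. In particular, some semi-static curve is recurrent.
\item[(F3)] If $a<m(K)$ and $y\ne y'$, then $\int(K-a)$ attains its minimum over curves of any duration from $y$ to $y'$ on an orbit segment of energy $-a$.
\item[(F4)] On a Lagrangian graph of class $c$ of $H-V$, every orbit is semi-static and every invariant probability measure is minimizing for $K=L-c+V$. In particular $\cN(K)=M$.
\end{itemize}

The perturbation has two parts, which play the roles of the pendulum and the bump in \cite{H1,B,CW}. The first is a sum of barriers, each vanishing on a loop of small mean action. After a barrier is added, minimizing orbits rarely leave the vicinity of its loop. They then supply a loop of much smaller mean action which takes up little more room. Repeating this at a fixed scale $\delta$ makes the mean action smaller than any given power of $\delta$. The second part is a tiny well, which every minimizing orbit must visit repeatedly; between two visits the orbit cannot afford to cross the barrier. To keep the rotation vector, we do all this continuously in $c$ and apply a fixed point theorem.

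Potentials vanishing on a closed curve are classical \cite{Ma,Co}, and periodic orbits of very small action are central to \cite{BQ,HLMXZ,Co}. There they are found in a given hyperbolic set, whereas here they are produced by repeated perturbation. A generic bound in finite-dimensional families, on the number of ergodic minimizing measures, was proved by Bernard and Contreras \cite{BC}.

Section 2 deals with a single cohomology class and proves Theorem \ref{single}. Section 3 introduces parameters and proves Theorems \ref{family} and \ref{main}.

\section{\sc Destruction of Lagrangian tori with a given cohomology class}

Fix $r\ge2$ and $0<\eps<1$. All systems that occur have $(c,V)$ in a fixed bounded subset of $H^1\times C^2$. The letter $C$ denotes positive constants which are uniform over this subset and independent of the scale $\delta$. We always take $\delta$ sufficiently small, and put
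\begin{equation}\label{scales}
\kappa=\delta^{r+\eps},\qquad \rho=\kappa\delta^2,\qquad \eta_*=\rho^{\,r+d+1}.
\end{equation}
For $F\subset M$, let $F^\delta$ be its open $\delta$-neighbourhood and $N_\delta(F)$ the least number of open $\delta$-balls covering it. Then $N_\delta(F^{2\delta})\le CN_\delta(F)$. A curve and its image are denoted by the same letter.

Loops have $A_K\ge0$, and a unit speed geodesic of length $l$ has $|A_K|\le Cl$. So a curve $\xi$ from $y$ to $y'$ satisfies
\begin{equation}\label{lip}
\begin{aligned}
A_K(\xi)&\ge-C\dist(y,y'),\\
A_K(\xi)&\le C\dist(y,y')\quad\text{if $\xi$ is a semi-static segment.}
\end{aligned}
\end{equation}
By (F2), semi-static curves have speed and acceleration at most $C$.

\begin{Definition}
An $(\eta,N)$-loop of $K$, at scale $\delta$, is a loop $\gamma$ with $A_K(\gamma)<\eta|\gamma|$ and $N_\delta(\gamma)\le N$.
\end{Definition}

\subsection{Barriers}

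A \emph{cutoff} of $F$ at scale $\delta$ is a smooth function $\chi:M\to[0,1]$, equal to $1$ on $F$ and to $0$ outside $F^\delta$, with $\|\chi\|_{C^j}\le C_j\delta^{-j}$ for all $j$. One is obtained from a partition of unity at scale $\delta/3$ by summing the terms whose support meets $F$. The \emph{barrier} around $F$ is $W=\kappa(1-\chi)$. By interpolation, $\|W\|_{C^r}\le C\delta^\eps$.

Suppose that a potential $W\ge0$ vanishes on a loop $\gamma$, and let $K'=K+W$. Then
\begin{equation}\label{rise}
0\le m(K')-m(K)\le A_K(\gamma)/|\gamma|,
\end{equation}
and every curve $\xi$ satisfies
\begin{equation}\label{identity}
\int_\xi W=A_{K'}(\xi)-A_K(\xi)+\big(m(K')-m(K)\big)|\xi|.
\end{equation}
If $A_K(\gamma)\le\eta|\gamma|$ and $\xi$ is a semi-static segment of $K'$, then (\ref{lip}) gives
\begin{equation}\label{rare}
\int_\xi W\le C+\eta|\xi|.
\end{equation}

\begin{Lemma}\label{cover}
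Let $F\ne\emptyset$, let $W\ge0$ be equal to $\kappa$ outside $F^\delta$, and let $\xi$ have speed at most $C$.
\begin{itemize}
\item[(a)] $N_\delta(\xi)\le C\big(N_\delta(F)+(\kappa\delta)^{-1}\int_\xi W\big)$.
\item[(b)] If $\xi$ meets $F^\delta$ and $\int_\xi W\le C\rho$, then $\xi\subset F^{2\delta}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Cut $\xi$ into arcs of duration $\delta/C$ and length less than $\delta$, with at most one shorter arc left over. The arcs meeting $F^\delta$ lie in $F^{2\delta}$. Every other full arc contributes $\kappa\delta/C$ to the integral. This proves (a). A passage from $F^\delta$ to the complement of $F^{2\delta}$ contributes at least $\kappa\delta/C=\rho/(C\delta)$, which proves (b).
\end{proof}

\subsection{Confinement by a well}

\begin{Lemma}\label{well}
If $K$ has an $(\eta_*,N)$-loop $\gamma$, there is $U\in C^\infty(M)$ with $\|U\|_{C^r}\le C\delta^\eps$ and $N_\delta(\cN(K+U))\le CN$.
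\end{Lemma}

\begin{proof}
Since $N_\rho(M)\le C\rho^{-d}$, the loop spends a fraction at least $\rho^d/C$ of its time in some ball $B(z,\rho)$. Let $\psi$ be a cutoff of this ball at scale $\rho$, and let $B\subset\gamma^\delta$ be the closed ball of radius $2\rho$ about $z$. Let $W$ be the barrier around $\gamma$, and put
\[
Z=\delta^\eps\rho^r\psi,\qquad U=W-Z,\qquad K'=K+U.
\]
Then $\|U\|_{C^r}\le C\delta^\eps$. Testing on $\gamma$, we find
\begin{equation}\label{drop}
m(K')\le m(K)+\eta_*-\delta^\eps\rho^{r+d}/C\le m(K)-\eta_*.
\end{equation}
Let $\xi$ be a semi-static segment of $K'$, from $y$ to $y'$, on which $Z=0$. By (\ref{drop}) and (\ref{lip}),
\[
\int_\xi W+\eta_*|\xi|\le A_{K'}(\xi)-A_K(\xi)\le C\dist(y,y').
\]
So a semi-static curve of $K'$ cannot avoid $B$ for a time longer than $C/\eta_*$. Each of its points outside $B$ therefore lies on such a segment $\xi$ with both ends in $B$, and then $\int_\xi W\le C\rho$. Lemma \ref{cover}(b) gives $\cN(K')\subset\gamma^{2\delta}$.
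\end{proof}

\subsection{Loops of small action}

It remains to create an $(\eta_*,N)$-loop with $N$ not much larger than $\delta^{1-r}$. We first show that the ends of a semi-static segment can be moved at quadratic cost.

\begin{Lemma}\label{splice}
Let $x$ be semi-static for $K$, let $t-s\ge2$, and let $y,y'$ lie within $4\delta$ of $x(s),x(t)$ respectively. There is a curve $\xi:[s,t]\to M$ from $y$ to $y'$, of speed at most $C$ and equal to $x$ on $[s+1,t-1]$, such that
\[
A_K(\xi)\le\Phi_K(y,y')+C\delta^2.
\]
In particular, if $y=y'$, then $\xi$ is a loop with $A_K(\xi)\le C\delta^2$.
\end{Lemma}

\begin{proof}
Let $v$ be the parallel field along $x$ with $\exp_{x(s)}v(s)=y$ and $|v|\le4\delta$. Fix a smooth function $\phi$ supported in $(-1,1)$ with $\phi(0)=1$. Consider the variation $\tau\mapsto\exp_{x(\tau)}(\lambda\phi(\tau-s)v(\tau))$, $0\le\lambda\le1$. The derivative of its action in $\lambda$ vanishes at $0$, since $x$ is an orbit. The second derivative is at most $C|v|^2$. So the action increases by at most $C\delta^2$.

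Doing the same near $t$, we obtain a curve $\tilde x$ on $[s-1,t+1]$ with $\tilde x(s)=y$, $\tilde x(t)=y'$ and
\begin{align*}
A_K(\tilde x)&\le\Phi_K(x(s-1),x(t+1))+C\delta^2\\
&\le A_K(\tilde x|_{[s-1,s]})+\Phi_K(y,y')+A_K(\tilde x|_{[t,t+1]})+C\delta^2.
\end{align*}
Take $\xi=\tilde x|_{[s,t]}$.
\end{proof}

The next lemma selects the scale.

\begin{Lemma}\label{start}
Suppose that $K(y,0)>m(K)$ for all $y\in M$. There are a smooth potential $U$ and a scale $\delta$, with $\|U\|_{C^r}$ and $\delta$ as small as we wish, such that $K+U$ has a $(\kappa/2,\,C\delta^{1-r-2\eps})$-loop $\gamma$ with $A_{K+U}(\gamma)\le\delta^{2-\eps}$.
\end{Lemma}

\begin{proof}
By the hypothesis and (F2), the semi-static curves of $K+U$ have speed at least $1/C$ whenever $\|U\|_{C^2}$ is small. Their acceleration is bounded. Hence, during any time interval of length $2$, such a curve spends a time at most $C\delta$ in any ball of radius $2\delta$.

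We construct systems $K_j$ and loops $\gamma_j$ of speed at most $C$, with $T_j=|\gamma_j|\ge2$ and $A_{K_j}(\gamma_j)\le a_j$. Take $K_0=K$ and any small $a_0>0$; Lemma \ref{splice}, applied to a recurrent semi-static curve, provides $\gamma_0$. At step $j$ define the scale $\delta_j$ by
\[
\kappa_j=\delta_j^{r+\eps}=4a_j/T_j.
\]
If $a_j\le\delta_j^{2-\eps}$, we stop. Otherwise let $K_{j+1}$ be $K_j$ plus the barrier around $\gamma_j$ at scale $\delta_j$, and let $x$ be semi-static for $K_{j+1}$.

By (\ref{rare}) with $\eta=\kappa_j/4$, the times at which $x$ is outside $\gamma_j^{\delta_j}$ have upper density at most $1/4$. So, for any $C_1$, there is an interval of length $C_1T_j$ at least half of which is spent in $\gamma_j^{\delta_j}$. This set is covered by $CT_j/\delta_j$ balls of radius $2\delta_j$, so one of these balls is occupied for a time at least $C_1\delta_j/(2C)$. If $C_1$ is a large constant, the first paragraph gives two visits at least $2$ apart in time. Lemma \ref{splice} then yields a loop $\gamma_{j+1}$ with
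\[
2\le T_{j+1}\le C_1T_j,\qquad
a_{j+1}:=C\delta_j^2\le Ca_j^{2/(2-\eps)}\le a_j^{1+\eps/2}.
\]

Thus $a_j\le a_0^{(1+\eps/2)^j}$ and $T_j\le C_1^jT_0$. Since $\delta_j^{r+\eps}\le2a_j$, the total $C^r$ norm of the barriers is at most $C\sum\delta_j^\eps$, which tends to $0$ with $a_0$. In particular the constants are uniform in $j$. The stopping condition is equivalent to $a_j^{r-2+2\eps}\le(4/T_j)^{2-\eps}$, so it is eventually met. At that step $T_j=4a_j/\kappa_j\le4\delta_j^{2-r-2\eps}$ and $N_{\delta_j}(\gamma_j)\le CT_j/\delta_j$, as required.
\end{proof}

From now on the scale stays fixed while the mean action is lowered.

\begin{Lemma}\label{descent}
Let $\gamma$ be an $(\eta,N)$-loop of $K$ with $A_K(\gamma)\le a$, where $\eta\le\kappa/2$ and $a\ge\delta^2$. Let $W$ be the barrier around $\gamma$. Then $K'=K+W$ has a $(\delta^\eps\eta,N')$-loop $\gamma'$ with
\[
A_{K'}(\gamma')\le Ca,\qquad N'=C\big(N+a\,\delta^{-r-1-3\eps}\big).
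\]
\end{Lemma}

\begin{proof}
Let $x$ be semi-static for $K'$, and let $E=\{t:\dist(x(t),\gamma)\le\delta\}$. By (\ref{rare}), this closed set is unbounded in both directions. Take $s,t\in E$ with $t-s\ge2$, and points $y,y'\in\gamma$ within $\delta$ of $x(s),x(t)$. Let $\xi$ be given by Lemma \ref{splice}. Split $\gamma$ into an arc from $y$ to $y'$ and an arc from $y'$ to $y$, and let $\gamma'$ be the loop obtained by replacing the first arc with $\xi$. The first arc has action at least $\Phi_{K'}(y,y')$, so
\[
A_{K'}(\gamma')\le A_{K'}(\gamma)+C\delta^2\le Ca.
\]
Apply (\ref{identity}) to $\gamma'$. Since $A_K(\gamma')\ge0$ and $|\gamma'|\le|\gamma|+t-s$, (\ref{rise}) gives
\begin{equation}\label{better}
\int_\xi W\le Ca+\eta(t-s).
\end{equation}
If $(s,t)$ is a gap of $E$, the left side is at least $\kappa(t-s-2)$. As $a\ge\kappa$, all gaps of $E$ have length at most $Ca/\kappa$.

We can therefore choose $s,t\in E$ with $T\le t-s\le2T$, where $T=\delta^{-2\eps}a/\eta$. Then $A_{K'}(\gamma')\le Ca<\delta^\eps\eta|\gamma'|$. Also $\int_\xi W\le C\delta^{-2\eps}a$ by (\ref{better}), and Lemma \ref{cover}(a) gives the bound on $N_\delta(\gamma')$.
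\end{proof}

\subsection{Proof of Theorem \ref{single}}

Let $K=L-c+V$ with $V\in\cC^r$. If $K(y,0)=m(K)$ for some $y$, the constant loop at $y$ is an $(\eta_*,1)$-loop at every scale. Otherwise, apply Lemma \ref{start}, and then apply Lemma \ref{descent} until the mean action is below $\eta_*$. By (\ref{scales}), the number of applications is bounded independently of $\delta$. Since initially $a=\delta^{2-\eps}$, we obtain an $(\eta_*,C\delta^{1-r-4\eps})$-loop. In both cases, Lemma \ref{well} gives a smooth $U$ and a scale $\delta$, with $\|U\|_{C^r}$ and $\delta$ arbitrarily small, such that
\[
N_\delta(\cN(K+U))\le C\delta^{1-r-4\eps}.
\]

Let $\mathcal O_n$ be the set of $V\in\cC^r$ such that $N_\delta(\cN(L-c+V))\le\delta^{1-r-1/n}$ for some $\delta<1/n$. It is open by (F2). Taking $\eps=1/(5n)$ above shows that it is dense. On $\bigcap_n\mathcal O_n$ the dimension is at most $r-1$. If $r<d+1$, the open condition $\cN(L-c+V)\ne M$ is therefore dense, and (F4) completes the proof.\qed

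\section{\sc Destruction of Lagrangian tori with a given rotation vector}

The perturbation of Section 2 changes the rotation vector that corresponds to $c$, and we cannot predict which class will correspond to $\omega$ afterwards. We therefore construct a perturbation for every class, continuously in the class. The scale in Lemma \ref{start} depends on the system, so we replace that lemma and Lemma \ref{descent} by a cruder argument valid at all scales.

Throughout, $P$ is a compact cube of dimension $k$, and $K_p=L-c_p+V_p$ with $(c_p,V_p)\in H^1\times\cC^r$ continuous in $p\in P$. Constants may depend on $k$ but not on $p$. A family $(U_p)$ of smooth potentials is \emph{admissible} if it is continuous in the $C^r$ norm and $\|U_p\|_{C^r}\le C\delta^\eps$.

\subsection{Barriers depending on parameters}

Suppose that each $p\in P$ is given a non-empty set $F_p\subset M$ and an open neighbourhood $O_p\subset P$. Divide $P$ into small equal cubes. Let $\theta_i:P\to[0,1]$ be continuous, equal to $1$ on the $i$-th cube, and supported in the concentric cube enlarged by the factor $3/2$. If the mesh is fine enough, each support lies in some $O_{p_i}$. Let $\chi_i$ be a cutoff of $F_{p_i}$ at scale $\delta$, and put
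\[
I(p)=\{i:p\in\operatorname{supp}\theta_i\},\qquad
F(p)=\bigcup_{i\in I(p)}F_{p_i},\qquad
W_p=\kappa\prod_i\big(1-\theta_i(p)\chi_i\big).
\]
The following properties are immediate.
\begin{itemize}
\item $I(p)$ has at most $2^k$ elements, and $I(q)\subset I(p)$ for $q$ near $p$.
\item $(W_p)$ is admissible, $W_p\ge0$, and $W_p=\kappa$ outside $F(p)^\delta$.
\item For each $p$ some $i$ has $\theta_i(p)=1$. For this $i$ we have $p\in O_{p_i}$ and $W_p=0$ on $F_{p_i}$.
\end{itemize}
If each $K_p$ has an $(\eta,N)$-loop $\gamma_p$, we apply this with $F_p=\gamma_p$ and
\[
O_p=\{q:A_{K_q}(\gamma_p)<\eta|\gamma_p|\},
\]
which is open by (F1). We call the result the \emph{barrier family} of these loops. Each $W_p$ then vanishes on an $(\eta,N)$-loop of $K_p$, and $N_\delta(F(p))\le2^kN$.

\begin{Lemma}\label{pdescent}
If each $K_p$ has an $(\eta,N)$-loop, with $N\ge\delta^{-r-1-3\eps}$, and $(W_p)$ is their barrier family, then each $K_p+W_p$ has a $(\delta^\eps\eta,CN)$-loop.
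\end{Lemma}

\begin{proof}
Let $\xi$ be a semi-static segment of $K_p+W_p$ of duration $T=\delta^{-2\eps}/\eta$. By (\ref{rare}), $\int_\xi W_p\le C\delta^{-2\eps}$, so $N_\delta(\xi)\le CN$ by Lemma \ref{cover}(a). Close $\xi$ by a shortest geodesic of unit speed; this adds at most $C/\delta$ balls. By (\ref{lip}), the resulting loop has action at most $C<\delta^\eps\eta T$.
\end{proof}

\subsection{Confinement by several wells}

For a given parameter there will now be several wells, and a semi-static curve may cross the barrier on its way from one to another. A second barrier deals with these passages.

\begin{Lemma}\label{pwell}
If each $K_p$ has an $(\eta_*,N)$-loop, with $N\ge\delta^{-r-1-\eps}$, there is an admissible family $(U_p)$ such that $N_\delta(\cN(K_p+U_p))\le CN$ for all $p$.
\end{Lemma}

\begin{proof}
Let $(W_p)$ be the barrier family of the loops. For each loop $\gamma_{p_i}$ choose $z_i$, $\psi_i$ and $B_i$ as in Lemma \ref{well}, and put
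\[
Z_p=\delta^\eps\rho^r\sum_i\theta_i(p)\psi_i,\qquad
K'_p=K_p+W_p-Z_p,\qquad
B(p)=\bigcup_{i\in I(p)}B_i\subset F(p)^\delta.
\]
The family $(Z_p)$ is admissible. Testing on a loop $\gamma_{p_i}$ with $\theta_i(p)=1$ gives $m(K'_p)\le m(K_p)-\eta_*$, as in (\ref{drop}). Hence every curve $\xi$ satisfies
\begin{equation}\label{tilde}
\tilde A_p(\xi):=A_{K'_p}(\xi)+\int_\xi Z_p\ \ge\ A_{K_p}(\xi)+\int_\xi W_p+\eta_*|\xi|.
\end{equation}
Outside $B(p)$ we have $\tilde A_p=A_{K'_p}$. So, by (\ref{lip}), a semi-static curve of $K'_p$ cannot avoid $B(p)$ for a time longer than $C/\eta_*$. Its part outside $B(p)$ thus consists of \emph{excursions}: segments with both ends in $B(p)$ and no other point there.

\medskip\noindent\textbf{Claim.} \emph{Every recurrent semi-static curve $x$ of $K'_p$ lies in $F(p)^{2\delta}$.}

\smallskip
Let $x|_{[s,t]}$ be an excursion. By recurrence there is $t'>t$ with $\dist(x(t'),x(s))\le\rho$, and then $A_{K'_p}(x|_{[s,t']})\le C\rho$. Choose $i\in I(p)$ with $x(t)\in B_i$, and delete the interval from $t$ to the last visit to $B_i$ in $[t,t']$. From there, continue to the first visit to a ball not yet used, delete up to the last visit to that ball, and so on. At most $2^k$ segments are deleted. Each has both ends in one ball, so its action is at least $-C\rho$.

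The remaining pieces of $x|_{[s,t']}$ include the excursion, and $Z_p$ vanishes on them. So their total $\tilde A_p$-action is at most $C\rho$. They can be joined into a loop by at most $2^k+1$ geodesics of length at most $4\rho$, so their total $A_{K_p}$-action is at least $-C\rho$. Now (\ref{tilde}) gives $\int_s^tW_p(x)\le C\rho$, and Lemma \ref{cover}(b) proves the claim.

\medskip
We next select connections between the wells. The functional $\tilde A_p$ is the action of $K_p+W_p-m(K'_p)$, and $m(K'_p)<m(K_p+W_p)$. By (F3), it has a minimizer $\sigma^p_{ij}$ among the curves from $z_i$ to $z_j$, of speed at most $C$. (If $z_i=z_j$, take the curve of duration zero.) Its value $\tilde\Phi_p(i,j)$ is at most $C$. By (\ref{tilde}), (\ref{lip}) and Lemma \ref{cover}(a),
\[
|\sigma^p_{ij}|\le C/\eta_*,\qquad \int_{\sigma^p_{ij}}W_p\le C,\qquad N_\delta(\sigma^p_{ij})\le CN.
\]
The uniform bounds on speed and duration show that $\tilde\Phi_p(i,j)$ is continuous in $p$. So $p$ has a neighbourhood $O'_p$ such that, for $q\in O'_p$,
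\begin{equation}\label{near}
I(q)\subset I(p),\qquad
\tilde A_q(\sigma^p_{ij})\le\tilde\Phi_q(i,j)+\rho\quad\text{for all }i,j\in I(p).
\end{equation}
Apply the construction of Subsection 3.1 to the neighbourhoods $O'_p$ and the sets
\[
G_p=F(p)^{2\delta}\cup\bigcup_{i,j\in I(p)}\sigma^p_{ij}.
\]
It gives an admissible family $W'_q\ge0$ and sets $G(q)$, with $N_\delta(G(q))\le CN$ and $W'_q=\kappa$ outside $G(q)^\delta$. Put $U_q=W_q-Z_q+W'_q$ and $K''_q=K_q+U_q$.

Fix $q$. There is $p$ such that $q\in O'_p$, $W'_q=0$ on $G_p$, and $F(q)^{2\delta}\subset G_p\subset G(q)$. By the claim, $W'_q$ vanishes along a recurrent semi-static curve of $K'_q$. Closing long segments of this curve by geodesics, we see that $m(K''_q)=m(K'_q)$. Therefore
\[
A_{K''_q}(\xi)=\tilde A_q(\xi)+\int_\xi W'_q-\int_\xi Z_q.
\]
As before, (\ref{tilde}) shows that the part of a semi-static curve of $K''_q$ outside $B(q)$ consists of excursions. Let $\xi$ be one of them, going from $B_i$ to $B_j$ with $i,j\in I(q)$. Joining its ends to $z_i$ and $z_j$ by short geodesics gives
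\[
A_{K''_q}(\xi)=\tilde A_q(\xi)+\int_\xi W'_q\ \ge\ \tilde\Phi_q(i,j)-C\rho+\int_\xi W'_q.
\]
On the other hand, $\xi$ is semi-static and $W'_q=0$ on $\sigma^p_{ij}$. By (\ref{near}),
\[
A_{K''_q}(\xi)\le A_{K''_q}(\sigma^p_{ij})+C\rho\le\tilde A_q(\sigma^p_{ij})+C\rho\le\tilde\Phi_q(i,j)+C\rho.
\]
Hence $\int_\xi W'_q\le C\rho$. Since $B(q)\subset G(q)$, Lemma \ref{cover}(b) gives $\cN(K''_q)\subset G(q)^{2\delta}$.
\end{proof}

\subsection{Proof of Theorem \ref{family}}

A constant loop is a $(C,\delta^{-r-1-3\eps})$-loop of every $K_p$. Apply Lemma \ref{pdescent} until the mean action is below $\eta_*$; the number of applications is bounded independently of $\delta$. Then apply Lemma \ref{pwell}. For every small $\delta$ we obtain an admissible family $(U_p)$ with
\begin{equation}\label{final}
N_\delta\big(\cN(K_p+U_p)\big)\le C\delta^{-r-1-3\eps}\qquad\text{for all }p\in P.
\end{equation}

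By (F2), the pairs $(c,V)$ such that $N_\delta(\cN(L-c+V))\le\delta^{-r-1-1/n}$ for some $\delta<1/n$ form an open set. Since $P$ is compact, the families $(V_p)$ for which every $(c_p,V_p)$ lies in this set form an open subset of $C^0(P,\cC^r)$. It is dense by (\ref{final}) with $\eps=1/(4n)$. The intersection over $n$ is the required residual set.\qed

\subsection{Proof of Theorem \ref{main}}

Let $D(V)$ be the set of minimizers of $c\mapsto\alpha_V(c)-\langle c,\omega\rangle$. By (F1), it is non-empty, compact and convex, and its graph is closed. Moreover, for $\|V\|_{C^0}\le1$ it lies in a fixed cube $P\subset H^1(M,\R)$.

Let $(V_c)_{c\in P}$ be a continuous family in $\cC^r$ with $\|V_c\|_{C^0}\le1$. Kakutani's theorem, applied to $c\mapsto D(V_c)$, gives a class $c\in D(V_c)$. For this class,
\[
\beta_{V_c}(\omega)-\langle c,\omega\rangle=m(L-c+V_c).
\]
So the measures attaining $\beta_{V_c}(\omega)$ are minimizing for $L-c+V_c$, and (F2) gives
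\begin{equation}\label{incl}
\cM^\omega(V_c)\subset\cN(L-c+V_c).
\end{equation}

(i) By Theorem \ref{family}, we can choose the family arbitrarily small and such that the right side of (\ref{incl}) has dimension at most $r+1$ for every $c\in P$. So $0$ lies in the closure of the set in question. Replacing $L$ by $L+V$, for any $V\in\cC^r$, gives density.

(ii) Choose $\eps$ with $r+1+3\eps<d$, and apply (\ref{final}) to $K_c=L-c$. Since $N_\delta(M)\ge\delta^{-d}/C$, we obtain a continuous family of smooth potentials, arbitrarily small in $C^r$, with
\begin{equation}\label{proper}
\cN(L-c+V_c)\ne M\qquad\text{for all }c\in P.
\end{equation}
At the fixed point, $\cM^\omega(V_c)\ne M$ by (\ref{incl}). Suppose that a Lagrangian graph of $H-V_c$ carries an invariant probability measure with rotation vector $\omega$. By (F4) this measure attains $\beta_{V_c}(\omega)$. Its support thus projects into $\cM^\omega(V_c)$, and cannot be the whole graph.

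(iii) Suppose that such a map $V\mapsto c(V)$ exists. After shrinking its domain, we may assume that its values lie in a cube $P$. For this cube, take a family $(V_p)_{p\in P}$ satisfying (\ref{proper}), small enough to lie in the domain. By Brouwer's theorem, $p=c(V_p)$ for some $p\in P$. Then $\cN(L-p+V_p)=M$ by (F4), which contradicts (\ref{proper}).\qed

\begin{Remark}
The three exponents can be compared informally. A loop of duration $T$ leaves holes of size $\delta$ as long as $T\ll\delta^{1-d}$, and a barrier around it is worth $T\delta^r$. This must exceed the cost of closing the loop. The cost is of order $1$ in Section 3 and of order $\delta^2$ in Section 2, which gives $r<d-1$ and $r<d+1$. For a linear flow the correction can be spread along the whole loop, at cost $\delta^2/T$, which gives the condition $r<2d$ of \cite{CW}. We do not know whether $d-1$ can be replaced by $2d$ in Theorem \ref{main}.
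\end{Remark}

\begin{thebibliography}{HLMXZ}
\small
\bibitem[BC]{BC} P. Bernard and G. Contreras, \emph{A generic property of families of Lagrangian systems}, Ann. of Math. 167 (2008).
\bibitem[B]{B} U. Bessi, \emph{An analytic counterexample to the KAM theorem}, Ergodic Theory Dynam. Systems 20 (2000).
\bibitem[BQ]{BQ} X. Bressaud and A. Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity 20 (2007).
\bibitem[CW]{CW} C.-Q. Cheng and L. Wang, \emph{Destruction of Lagrangian torus for positive definite Hamiltonian systems}, Geom. Funct. Anal. 23 (2013).
\bibitem[Co]{Co} G. Contreras, \emph{Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces}, arXiv:2408.01009.
\bibitem[CFR]{CFR} G. Contreras, A. Figalli and L. Rifford, \emph{Generic hyperbolicity of Aubry sets on surfaces}, Invent. Math. 200 (2015).
\bibitem[CI]{CI} G. Contreras and R. Iturriaga, \emph{Global minimizers of autonomous Lagrangians}, IMPA, Rio de Janeiro, 1999.
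\bibitem[CP]{CP} G. Contreras and G. P. Paternain, \emph{Connecting orbits between static classes for generic Lagrangian systems}, Topology 41 (2002).
\bibitem[FGS]{FGS} A. Fathi, A. Giuliani and A. Sorrentino, \emph{Uniqueness of invariant Lagrangian graphs in a homology or a cohomology class}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 8 (2009).
\bibitem[FR]{FR} A. Figalli and L. Rifford, \emph{Closing Aubry sets I, II}, Comm. Pure Appl. Math. 68 (2015).
\bibitem[Fo]{Fo} G. Forni, \emph{Analytic destruction of invariant circles}, Ergodic Theory Dynam. Systems 14 (1994).
\bibitem[H1]{H1} M. R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, Ast\'erisque 103--104 (1983).
\bibitem[H2]{H2} M. R. Herman, \emph{Non existence of Lagrangian graphs}, manuscript, 1990.
\bibitem[HLMXZ]{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, \emph{Ergodic optimization theory for a class of typical maps}, arXiv:1904.01915.
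\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).
\bibitem[M1]{M1} J. N. Mather, \emph{Destruction of invariant circles}, Ergodic Theory Dynam. Systems 8 (1988).
\bibitem[M2]{M2} J. N. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991).
\bibitem[P]{P} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982).
\bibitem[S]{S} D. Salamon, \emph{The Kolmogorov--Arnold--Moser theorem}, Math. Phys. Electron. J. 10 (2004).
\end{thebibliography}

\end{document}
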